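\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{ex}[thm]{EXAMPLE}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{problem}[thm]{PROBLEM}

\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title[The type as a complete invariant]{The type of an odometer as a complete invariant of stable orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Hurder and Lukina attached a Steinitz order and a type to every odometer, and proved that return equivalent odometers have the same type. We show that for odometers of virtually polycyclic groups, free or not, the Steinitz order is a complete invariant of topological orbit equivalence, and the type is a complete invariant of stable orbit equivalence. For any countable group, an odometer without essential holonomy is orbit equivalent to a $\ZZ$-odometer exactly when its orbit relation embeds continuously in $E_0$. The main tool is an absorption theorem with no \'etale hypotheses. It also shows that free minimal Cantor actions of virtually polycyclic groups and of locally nilpotent groups are orbit equivalent to $\ZZ$-actions, which extends the theorem of Giordano, Matui, Putnam and Skau for $\ZZ^d$.
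\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

A single Steinitz number determines a $\ZZ$-odometer up to conjugacy. Hurder and Lukina \cite{HLtype} defined this number for odometers of non-abelian groups, and showed that its asymptotic class, the \emph{type}, is preserved by return equivalence. The converse already fails for $\ZZ^2$, and they asked for a classification of the odometers whose type invariants agree \cite[Problem~1.13]{HLtype}. In this paper we show that the type is preserved by a much coarser relation, stable orbit equivalence, and that for this relation the converse holds for all odometers of virtually polycyclic groups. The method applies to other minimal Cantor actions as well. We start with the definitions.

\subsection{Odometers and their types}

All groups are countable, and act by homeomorphisms. An \emph{odometer} $(\fX,\Gamma,\Phi)$ is a minimal equicontinuous action of $\Gamma$ on a Cantor space $\fX$. It is conjugate to the action on $\varprojlim \Gamma/\Gamma_\ell$ for a properly descending chain $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ of finite index subgroups, which need not be normal. Its \emph{Steinitz order} is the formal product of prime powers
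\[
\xi(\fX,\Gamma,\Phi)={\rm lcm}\{[\Gamma:\Gamma_\ell]\mid \ell\geq 0\} \ .
\]
Two Steinitz numbers $\xi,\xi'$ have the same \emph{type} if $m\xi=m'\xi'$ for some positive integers $m,m'$. The type of $\xi(\fX,\Gamma,\Phi)$ is written $\tau[\fX,\Gamma,\Phi]$.

A point $x$ \emph{has holonomy} if some $\gamma\in\Gamma$ fixes $x$ but is not the identity on any neighborhood of $x$. An odometer has \emph{essential holonomy} if these points have positive measure for its unique invariant probability measure \cite{HLhol}. Free odometers have none, and neither do odometers of virtually polycyclic groups (Lemma~\ref{lem-holonomy}).

\subsection{Orbit equivalence and tail codes}

By a \emph{Stone space} we mean a compact, metrizable, totally disconnected space. For an equivalence relation $R$ on $X$ and $Y\subset X$, write $R|Y$ for the restriction of $R$ to $Y$, and $R[Y]$ for the saturation of $Y$. The relation generated by $R$ and $S$ is $R\vee S$. We write $R\cong R'$ if a homeomorphism of the underlying spaces carries $R$ onto $R'$. The orbit relation of an action $\Phi$ is $R_\Phi$.

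\begin{defn}\label{def-oe}
Minimal Cantor actions $(\fX,\Gamma,\Phi)$ and $(\fX',\Gamma',\Phi')$ are \emph{orbit equivalent} if $R_\Phi\cong R_{\Phi'}$. They are \emph{stably orbit equivalent} if $R_\Phi|U\cong R_{\Phi'}|U'$ for some non-empty clopen sets $U\subset\fX$ and $U'\subset\fX'$.
\end{defn}

No continuity of the orbit cocycles is required. A return equivalence in the sense of \cite{HLtype} conjugates the actions induced on two adapted clopen sets, and so is a special kind of stable orbit equivalence.

For sequences $u=(u_n)_{n\geq0}$ and $v=(v_n)_{n\geq0}$, write $u\sim v$ if $u_n=v_n$ for all large $n$. This is the \emph{tail relation}. On $\{0,1\}^{\NN}$ it is usually called $E_0$.

\begin{defn}\label{def-code}
A \emph{tail code} for an equivalence relation $R$ on a Stone space $X$ is a continuous injection $f=(f_n)\colon X\to\prod_{n\geq0}D_n$, where the sets $D_n$ are finite, such that $(x,y)\in R$ if and only if $f(x)\sim f(y)$.
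\end{defn}

Writing symbols as binary blocks shows that $R$ has a tail code exactly when it embeds continuously in $E_0$.

\subsection{Results}

The theorem of Hurder and Lukina \cite[Theorem~1.5]{HLtype} states that the Steinitz order is well-defined, and that return equivalent odometers have equal types. An elementary argument with invariant measures weakens the hypothesis.

\begin{thm}\label{thm-invariance}
Orbit equivalent odometers have the same Steinitz order. Stably orbit equivalent odometers have the same type.
\end{thm}

Our main result is the converse.

\begin{thm}\label{thm-main}
Let $(\fX,\Gamma,\Phi)$ and $(\fX',\Gamma',\Phi')$ be odometers, not necessarily free, where $\Gamma$ and $\Gamma'$ are virtually polycyclic.
\begin{enumerate}
\item They are orbit equivalent if and only if $\xi(\fX,\Gamma,\Phi)=\xi(\fX',\Gamma',\Phi')$.
\item They are stably orbit equivalent if and only if $\tau[\fX,\Gamma,\Phi]=\tau[\fX',\Gamma',\Phi']$.
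\end{enumerate}
\end{thm}

For $\ZZ^d$-odometers, part (1) is due to Giordano, Putnam and Skau \cite[Theorem~1.5]{GPS2019}, and rests on \cite{GMPS2010}. Theorem~\ref{thm-main} covers all finitely generated nilpotent groups, and also groups of exponential growth. It follows from the next two results, the first of which places no restriction on the group.

\begin{thm}\label{thm-criterion}
For an odometer $(\fX,\Gamma,\Phi)$ without essential holonomy, the following are equivalent:
\begin{enumerate}
\item $R_\Phi$ has a tail code;
\item the action is orbit equivalent to the $\ZZ$-odometer with the same Steinitz order;
\item the action is stably orbit equivalent to some $\ZZ$-odometer.
\end{enumerate}
Both conclusions of Theorem~\ref{thm-main} hold for any two odometers without essential holonomy which satisfy these conditions.
\end{thm}

\begin{thm}\label{thm-codes}
The orbit relation of an action of $\Gamma$ on a Stone space has a tail code in each of the following cases:
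\begin{enumerate}
\item the action is free and has finite dynamic asymptotic dimension;
\item $\Gamma$ is virtually polycyclic, and the action is arbitrary.
\end{enumerate}
\end{thm}

Continuous embeddings in $E_0$ were constructed by Boykin and Jackson \cite{BJ2007} for the shift action of $\ZZ$, by Gao and Jackson \cite{GJ2015} for that of $\ZZ^d$, and by Schneider and Seward \cite{SS2024} for free actions of locally nilpotent groups. The Borel versions of both parts of Theorem~\ref{thm-codes} come from the work of Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST2023}. The new point is that the code can be kept continuous across the sets where the stabilizer changes.

The passage from a tail code to an orbit equivalence is made by an absorption theorem. The terms in its statement are recalled in Section~\ref{subsec-AF}.

\begin{thm}\label{thm-absorption}
Let $S$ be a minimal AF relation on a Cantor space $X$, and let $R\supset S$ be an equivalence relation such that $\{x\mid R[x]\neq S[x]\}$ is covered by countably many closed $S$-thin sets. Then $R\cong S$ if and only if $R$ has a tail code.
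\end{thm}

Absorption theorems originate in \cite{GPS2004,GMPS2008}. The strongest earlier one is due to Matui \cite[Theorem~3.2]{Matui2008}; see also Melleray \cite{Melleray2025}. It requires that $R=S\vee Q$, where $Q$ is an AF relation on a thin \emph{\'etale} set $Y$, and is an \emph{\'etale} extension of $S|Y$. Arranging these conditions accounts for much of the Euclidean geometry in \cite{GMPS2010}. Theorem~\ref{thm-absorption} does without them, and this has consequences beyond odometers.

\begin{thm}\label{thm-free}
A free, minimal, almost finite Cantor action is orbit equivalent to a minimal $\ZZ$-action if and only if its orbit relation has a tail code. In particular, every free minimal Cantor action of $\Gamma$ is orbit equivalent to a minimal $\ZZ$-action if $\Gamma$ is virtually solvable of finite Pr\"ufer rank (for example, virtually polycyclic), or locally nilpotent, or the lamplighter group $(\ZZ/2\ZZ)\wr\ZZ$.
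\end{thm}

For $\Gamma=\ZZ^d$ this is the theorem of Giordano, Matui, Putnam and Skau \cite{GMPS2010}. To our knowledge it is new already for the integer Heisenberg group. Glasner and Liu \cite{GL2026} recently proved that all free Cantor actions of infinite amenable groups are almost finite, so the criterion applies to all such minimal actions. They also found a minimal homeomorphism with the same invariant measures, and Elliott and Niu \cite{EN2026} obtained a measure-theoretic form of orbit equivalence with a minimal homeomorphism. Theorem~\ref{thm-free} gives a homeomorphism which matches every orbit.

Two questions are left open.

\begin{problem}
Does the orbit relation of every odometer of an amenable group have a tail code?
\end{problem}

A positive answer would make these relations Borel hyperfinite, which is a case of the question of Weiss discussed in \cite{CJMST2023}.

\begin{problem}
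Does Theorem~\ref{thm-criterion} hold for odometers with essential holonomy?
\end{problem}

\subsection{Solenoidal manifolds}

A \emph{solenoidal manifold} $\cM$ is the inverse limit of a tower of proper finite coverings of closed connected manifolds. It fibers over the base $M_0$ of the tower with Cantor fiber, and its path components are called \emph{leaves}. The type $\tau[\cM]$ of the product of the covering degrees is a homeomorphism invariant \cite{HLtype}. For a large class of bases, including all infra-solvmanifolds, we can say exactly what it records.

\begin{cor}\label{cor-solenoids}
Let $\cM$ and $\cM'$ be solenoidal manifolds, of any dimensions, whose bases have virtually polycyclic fundamental groups. Then $\tau[\cM]=\tau[\cM']$ if and only if there is a homeomorphism $h$ between non-empty clopen subsets of their fibers such that $x,y$ lie in the same leaf exactly when $h(x),h(y)$ do.
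\end{cor}

\subsection{Structure}

Section~\ref{sec-basics} fixes notation and states the results we quote.

Section~\ref{sec-absorption} proves the absorption theorem.

Section~\ref{sec-codes} constructs tail codes, and is independent of Section~\ref{sec-absorption}.

Section~\ref{sec-proofs} deduces the classification results.

Section~\ref{sec-examples} applies them to examples.

\section{Cantor actions and AF relations}\label{sec-basics}

\subsection{Basic concepts}\label{subsec-basics}

Let $\fX=\varprojlim\Gamma/\Gamma_\ell$ be an odometer. The fibers of the map $\fX\to\Gamma/\Gamma_\ell$ form a clopen partition $\cP_\ell$, whose atoms are permuted transitively by $\Gamma$. Let $U_\ell$ be the atom over the trivial coset, and set $n_\ell=\#\cP_\ell=[\Gamma:\Gamma_\ell]$. Every clopen set is a union of atoms of $\cP_\ell$ for all large $\ell$. The unique invariant probability measure $\mu$ gives each atom of $\cP_\ell$ mass $1/n_\ell$.

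We use without comment that a tail code for $R$ restricts to a tail code for $R|Y$ when $Y$ is closed.

\subsection{AF relations}\label{subsec-AF}

An \emph{AF relation} is an \'etale equivalence relation on a Stone space which is an increasing union of compact open subrelations. By \cite[Theorem~3.9]{GPS2004}, every AF relation has the following form. The space $X$ consists of the infinite paths $x=(x_0,x_1,\ldots)$ from the root of a Bratteli diagram, the $x_m$ being edges, and $S=\bigcup_nS_n$, where
\[
S_n=\{(x,y)\mid x_m=y_m \text{ for all } m\geq n\} \ .
\]
In particular, an AF relation has a tail code. An element of $S_n$ has the form $(pt,qt)$, where $p,q$ are paths of length $n$ with the same endpoint and $t$ is an infinite continuation. Its basic neighborhoods in $S$ consist of the pairs $(pt',qt')$ with $t'$ near $t$. An open subrelation of an AF relation is AF \cite[Proposition~3.12]{GPS2004}. The relation $S$ is \emph{minimal} if all its classes are dense.

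A closed set $Y\subset X$ is called
\begin{itemize}
\item \emph{thin} if it is null for every $S$-invariant probability measure;
\item \emph{\'etale} if, whenever $pt,qt\in Y$, we have $pt'\in Y\Leftrightarrow qt'\in Y$ for all $t'$ near $t$;
\item \emph{sparse} if it meets each $S$-class at most once.
\end{itemize}
A sparse set $Y$ is \'etale. If $S$ is minimal and $X$ is a Cantor space, then $Y$ is also thin, since $\nu(Y)\cdot\min_x\#S_n[x]\leq1$ for all $n$ and all invariant probability measures $\nu$.

We quote the following three results. Parts (1) and (2) are contained in Theorem~2.1 and Lemma~3.1 of \cite{Matui2008}. Part (3) is the case of sparse sets in \cite[Lemma~4.15]{GPS2004}, of which another proof is given in \cite{Melleray2025}.

\begin{thm}\label{thm-quoted}
Let $S$ be a minimal AF relation on a Cantor space $X$.
\begin{enumerate}
\item Let $Y$ be thin and \'etale, and let $V$ be an equivalence relation on $Y$ which is open in $S|Y$. Then there is a minimal open subrelation $S'\subset S$ with $S'|Y=V$ and $S=S'\vee(S|Y)$.
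\item Let $Y$ be thin and \'etale, and let $Q$ be an AF relation on a Stone space. Then $Q\cong S|Z$ for some thin set $Z\subset X$ disjoint from $S[Y]$.
\item Every homeomorphism between two sparse subsets of $X$ extends to a homeomorphism of $X$ which carries $S$ onto $S$.
\end{enumerate}
\end{thm}

Let $\Lambda$ act on a Stone space $Z$. The groupoid $\Lambda\ltimes Z$ consists of the arrows $(\lambda,z)$ from $z$ to $\lambda z$. A subgroupoid $\cL$ is \emph{bounded} if $\cL\subset F\times Z$ for a finite set $F\subset \Lambda$. It is \emph{principal} if $(\lambda,z)\in\cL$ and $\lambda z=z$ imply $\lambda=e$. Its \emph{relation} is $\{(z,\lambda z)\mid(\lambda,z)\in\cL\}$.

\begin{lemma}\label{lem-AF}
Let $\cL\subset\Lambda\ltimes Z$ be an increasing union of open, bounded, principal subgroupoids which contain all the units. Then the relation of $\cL$ is AF.
\end{lemma}

\proof
Exhaust $\cL$ by an increasing sequence of symmetric compact open sets $C$ containing the units. Each $C$ lies in a subgroupoid contained in some $F\times Z$ with $F$ finite. That subgroupoid has at most $\#F$ arrows with a given source. Hence the subgroupoid generated by $C$ is the product $C^{\#F}$, which is compact and open.
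\endproof

\subsection{Dynamic asymptotic dimension}\label{subsec-dad}

Let $\Lambda$ act freely on a subspace $W$ of a Stone space, and consider the following condition.
\begin{itemize}
\item[$(*_d)$] For each finite $F\subset\Lambda$ there is a cover of $W$ by relatively clopen sets $W_0,\ldots,W_d$ such that, for each $i$, the equivalence relation on $W_i$ generated by the pairs $(w,\lambda w)\in W_i\times W_i$ with $\lambda\in F$ has classes of bounded cardinality.
\end{itemize}
For compact $W$, this says that the \emph{dynamic asymptotic dimension} \cite{GWY2017} is at most $d$.

A free action on a Stone space is \emph{almost finite} \cite{Kerr2020} if, for each finite $F\subset\Lambda$ containing $e$ and each $\delta>0$, there are clopen sets $C_1,\ldots,C_r$ and finite sets $J_1,\ldots,J_r\subset\Lambda$ with $\#(FJ_j)<(1+\delta)\#J_j$, such that the sets $gC_j$, for $g\in J_j$ and $1\leq j\leq r$, partition the space.

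\begin{thm}\cite[Theorems~1.3 and~1.4, Lemma~2.1]{CJMST2023}\label{thm-CJMST}
Let $\Lambda$ act freely on a Stone space. If $\Lambda$ is virtually solvable of finite Pr\"ufer rank, or is the lamplighter group, then the action has finite dynamic asymptotic dimension. If $\Lambda$ is amenable and each finitely generated subgroup acts with finite dynamic asymptotic dimension, then the action is almost finite.
\end{thm}

Compactness can be dropped by a standard coloring argument.

\begin{lemma}\label{lem-noncompact}
A free action of a virtually polycyclic group $\Lambda$ on a subspace $W$ of a Stone space satisfies $(*_d)$ for some $d$.
\end{lemma}

\proof
Fix $\lambda\neq e$. Partition $W$ into a sequence of relatively clopen sets, each disjoint from its $\lambda$-translate. Treating these sets in order, give each point $w$ the least color not already given to $\lambda w$ or $\lambda^{-1}w$. This defines a continuous map $\chi_\lambda\colon W\to\{0,1,2\}$ with $\chi_\lambda(\lambda w)\neq\chi_\lambda(w)$ for all $w$.

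Let $\Omega$ be the Stone space of all families $(\omega_\lambda)_{\lambda\neq e}$ of maps $\omega_\lambda\colon\Lambda\to\{0,1,2\}$ satisfying $\omega_\lambda(\lambda g)\neq\omega_\lambda(g)$ for all $g$. The action $(h\omega)_\lambda(g)=\omega_\lambda(gh)$ is free, so it satisfies some $(*_d)$ by Theorem~\ref{thm-CJMST}. The formula $\omega_\lambda(g)=\chi_\lambda(gw)$ defines a continuous equivariant map $W\to\Omega$, which is injective on each orbit. Pull back the covers by this map.
\endproof

\section{Absorption}\label{sec-absorption}

In this section $S$ is a minimal AF relation on a Cantor space $X$, presented by a Bratteli diagram. The main step is to split $S$ along a thin set which is not assumed to be \'etale.

\subsection{Splitting along a thin set}

\begin{lemma}\label{lem-hull}
Every thin set $Y$ is contained in a thin \'etale set.
\end{lemma}

\proof
For $m<n$, let $G(m,n)$ be the clopen set of paths which agree with some point of $Y$ in the positions $m,\ldots,n-1$. As $n\to\infty$, these sets decrease to $S_m[Y]$, which is null for every invariant measure. The invariant probability measures form a compact set. So by Dini's theorem we can choose $0=m_0<m_1<\cdots$ with $\nu(G(m_k,m_{k+1}))\leq2^{-k}$ for all such measures $\nu$. Then $\widetilde Y=\bigcap_kG(m_k,m_{k+1})$ is thin and contains $Y$.

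Suppose that $pt,qt\in\widetilde Y$. After lengthening $p$ and $q$, we may assume that their length is some $m_k$. Both then satisfy the first $k$ conditions defining $\widetilde Y$, and the remaining conditions involve only the continuation. So $pt'\in\widetilde Y$ if and only if $qt'\in\widetilde Y$.
\endproof

Next, we divide each $S$-class into Voronoi cells around the points of $Y$. Fix a linear order on the edges of the diagram. Compare two $S$-related paths at the last position where they differ. This orders each $S$-class linearly, and every $S_m$-class is a finite interval. For a set $A\subset X$ and $x\in S[A]$, define
\[
\rho_A(x)=\min\,(A\cap S_m[x]) \ , \quad \text{where $m$ is least such that } A\cap S_m[x]\neq\emptyset \ .
\]
Since $S_0$ is equality, $\rho_A$ is the identity on $A$. The point of this rule for breaking ties is that deleting centers only merges cells.

\begin{lemma}\label{lem-merge}
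If $A'\subset A$ and $x\in S[A']$, then $\rho_{A'}(\rho_A(x))=\rho_{A'}(x)$.
\end{lemma}

\proof
Call the classes of the relations $S_m$ \emph{balls}. Two balls are disjoint or nested. Let $b$ be the smallest ball containing $x$ which meets $A$, and let $z=\rho_A(x)=\min(A\cap b)$.

If $b$ misses $A'$, then a ball meeting $A'$ contains $x$ if and only if it contains $b$, and likewise for $z$. So $\rho_{A'}(x)=\rho_{A'}(z)$.

If $b$ meets $A'$, then $\rho_{A'}(x)=\min(A'\cap b)$. The smallest ball $c$ which contains $z$ and meets $A'$ lies in $b$, and
\[
z\leq\min(A'\cap b)\leq\min(A'\cap c)=\rho_{A'}(z) \ .
\]
As $c$ is an interval, it contains the middle term. So the second inequality is an equality.
\endproof

\begin{lemma}\label{lem-open}
Let $Y\subset X$ be closed. Let $V$ consist of the pairs $(x,y)\in S$ such that either $x\notin S[Y]$, or $\rho_Y(x)=\rho_Y(y)$. Then $V$ is an open subrelation of $S$.
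\end{lemma}

\proof
Clearly $V$ is an equivalence relation. Let $(pt,qt)\in V$, where $p,q$ have length $n$. Let $P$ be the finite set of paths from the root to the endpoint of $p$. For each continuation $t'$, identify $S_n[pt']$ with $P$. The order and the balls induced on $P$ do not depend on $t'$. Set $A(t')=\{r\in P\mid rt'\in Y\}$. As $Y$ is closed, $A(t')\subset A(t)$ for all $t'$ near $t$. Fix such a $t'$.

Suppose that $A(t')$ is empty. Then $pt'$ and $qt'$ lie in the same balls meeting $Y$, if there are any, and so $(pt',qt')\in V$.

Otherwise $A(t)$ is also non-empty, and the assumption $(pt,qt)\in V$ says that $\rho_{A(t)}(p)=\rho_{A(t)}(q)$. Lemma~\ref{lem-merge} gives $\rho_{A(t')}(p)=\rho_{A(t')}(q)$, and again $(pt',qt')\in V$.
\endproof

\begin{prop}\label{prop-split}
For every non-empty thin set $Y$ there is a minimal open subrelation $S'\subset S$ such that $Y$ is sparse for $S'$, and $S=S'\vee(S|Y)$.
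\end{prop}

\proof
Take $\widetilde Y\supset Y$ from Lemma~\ref{lem-hull}, and the relation $V$ defined by $Y$ in Lemma~\ref{lem-open}. Theorem~\ref{thm-quoted}(1) gives a minimal open subrelation $S'$ with $S'|\widetilde Y=V|\widetilde Y$ and $S=S'\vee(S|\widetilde Y)$. Since $V|Y$ is equality, $Y$ is sparse for $S'$.

Let $(x,y)\in S|\widetilde Y$. If $x\notin S[Y]$, then $(x,y)\in V|\widetilde Y\subset S'$. Otherwise, the pairs $(x,\rho_Y(x))$ and $(y,\rho_Y(y))$ lie in $V|\widetilde Y$, and $(\rho_Y(x),\rho_Y(y))\in S|Y$. Thus $S|\widetilde Y\subset S'\vee(S|Y)$, and the claim follows.
\endproof

\subsection{Proof of Theorem~\ref{thm-absorption}}

The next proof is the argument with infinitely many copies from \cite{GPS2004,GMPS2008,Matui2008}. By Proposition~\ref{prop-split}, the copies no longer have to be \'etale.

\begin{prop}\label{prop-glue}
Let $Y$ be a non-empty sparse set, and let $Q$ be an equivalence relation on $Y$ with a tail code. Then $S\vee Q\cong S$.
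\end{prop}

\proof
Let $Z=(Y\times\NN)\cup\{\infty\}$ be the one-point compactification, where $\NN=\{0,1,\ldots\}$. Let $\widetilde Q$ be the relation on $Z$ which is a copy of $Q$ on each $Y\times\{j\}$, and relates no other distinct points. Let $f$ be a tail code for $Q$, and let $*$ be a new symbol. Set $\tilde f_n(\infty)=*$, and
\[
\tilde f_n(y,j)=* \ \text{ for } n<j \ , \qquad \tilde f_n(y,j)=(j,f_{n-j}(y)) \ \text{ for } n\geq j \ .
\]
Then $\tilde f$ is a tail code for $\widetilde Q$. The tail relation on a product of finite sets is AF. So by Theorem~\ref{thm-quoted}(2), we may regard $Z$ as a thin subset of $X$, disjoint from $S[Y]$, with $S|Z=\widetilde Q$.

Proposition~\ref{prop-split} gives a minimal AF relation $S'\subset S$ for which $Z$ is sparse, and $S=S'\vee\widetilde Q$. The set $Y\cup Z$ is also sparse for $S'$, because $Y$ is sparse for $S$ and $S[Y]$ misses $Z$. The homeomorphism $Y\cup Z\to Z$ defined by
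\[
y\mapsto(y,0) \ , \qquad (y,j)\mapsto(y,j+1) \ , \qquad \infty\mapsto\infty
\]
carries $Q\cup\widetilde Q$ onto $\widetilde Q$. By Theorem~\ref{thm-quoted}(3), it extends to a homeomorphism of $X$ preserving $S'$. The extension carries $S\vee Q=S'\vee\widetilde Q\vee Q$ onto $S'\vee\widetilde Q=S$.
\endproof

We now prove Theorem~\ref{thm-absorption}. If $R\cong S$, then $R$ has a tail code because $S$ does. Conversely, assume that $R$ has a tail code, and let $M_0,M_1,\ldots$ be thin sets covering $\{x\mid R[x]\neq S[x]\}$.

Choose a point $z$, and clopen neighborhoods $O_j$ decreasing to $\{z\}$. By minimality and compactness, there are integers $m_j$ with $S_{m_j}[O_j]=X$. The set
\[
Y=\{z\}\cup\bigcup_j\big(S_{m_j}[M_j]\cap O_j\big)
\]
is closed. It is thin, as invariant probability measures have no atoms. Moreover, $S[Y]$ contains every $M_j$. So both points of any pair in $R\setminus S$ lie in $S[Y]$, which gives $R=S\vee(R|Y)$.

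Let $S'$ be given by Proposition~\ref{prop-split} for $Y$. Then
\[
S=S'\vee(S|Y) \ , \qquad R=S'\vee(R|Y) \ .
\]
Both $S|Y$ and $R|Y$ have tail codes. Two applications of Proposition~\ref{prop-glue} to $S'$ yield $R\cong S'\cong S$. \qed

\section{Tail codes}\label{sec-codes}

\subsection{A sum theorem}

We allow the coordinates of a code to take values in any discrete set of symbols. By compactness, each coordinate takes only finitely many values. Let $R$ be an equivalence relation on a Stone space, and let $Y_j$ be closed subsets. Tail codes $c^j$ for the relations $R|Y_j$ are \emph{compatible} if
\[
(y,y')\in R \iff c^j(y)\sim c^{j'}(y') \qquad \text{for all } y\in Y_j \text{ and } y'\in Y_{j'} \ .
\]

\begin{lemma}\label{lem-key}
Let $T\subset R$ be equivalence relations on a Stone space $Z$, where $T$ has a tail code. Let $Y_0,Y_1,\ldots$ be closed sets with compatible tail codes $c^j$ for $R|Y_j$. Set $C=T[\bigcup_jY_j]$, and assume that $R[z]=T[z]$ for all $z\notin C$. Let $\Sigma$ be an infinite set of symbols not used by any $c^j$. Then $R$ has a tail code $f$ such that:
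\begin{enumerate}
\item if $z\in C$, then $f(z)\sim c^j(y)$ for some $j$ and some $y\in Y_j\cap T[z]$;
\item if $z\notin C$, then infinitely many entries of $f(z)$ lie in $\Sigma$.
\end{enumerate}
\end{lemma}

\proof
The code will copy the code of a point of $\bigcup_jY_j$ which appears to be related to $z$. Each time this guess is refuted, it writes a symbol from $\Sigma$ and makes a new guess.

Let $t$ be a tail code for $T$. If every $Y_j$ is empty, rewrite $t$ in symbols from $\Sigma$. Otherwise, we may assume that $Y_0\neq\emptyset$. Set $q_k(z)=(t_m(z))_{m\geq k}$, and let $T_k$ be the relation $q_k(z)=q_k(z')$. Then $T_0$ is equality and $T=\bigcup_kT_k$.

For each $k\geq0$, partition each of $Y_0,\ldots,Y_k$ into finitely many non-empty closed pieces on which $t_0,\ldots,t_{k-1}$ are constant. Call these the pieces of \emph{level} $k$. List all pieces, in order of level, as $A_0,A_1,\ldots$, and let $k_i$ be the level of $A_i$. Every level occurs, and only finitely often. Let $a^i$ be the restriction to $A_i$ of the code $c^j$ of the set $Y_j$ from which it was cut.

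The map $q_{k_i}$ is injective on $A_i$, and a non-empty closed subset of a Stone space is a retract. Compose $q_{k_i}$ with a retraction of $q_{k_i}(Z)$ onto $q_{k_i}(A_i)$, and then with the inverse of $q_{k_i}|A_i$. This gives a continuous map $r_i\colon Z\to A_i$ which is constant on $T_{k_i}$-classes, and satisfies $(z,r_i(z))\in T_{k_i}$ for all $z\in T_{k_i}[A_i]$. Define
\[
N_{i,n}=\{z\in Z\mid \text{there is } y\in A_i \text{ with } t_m(z)=t_m(y) \text{ for all } k_i\leq m<n\} \ .
\]
These sets are clopen and $T_{k_i}$-saturated. They equal $Z$ for $n\leq k_i$, and decrease to $T_{k_i}[A_i]$ as $n\to\infty$. Note that $C=\bigcup_iT_{k_i}[A_i]$.

Let $i_n(z)$ be the least $i$ with $z\in N_{i,n}$. For $i=i_n(z)$, set $\kappa_n(z)=k_i$ and $u^n(z)=a^i(r_i(z))$. The function $i_n$ is locally constant, $i_0=0$, $i_n\leq i_{n+1}$, and $\kappa_n\leq n$. Call $n$ a \emph{jump} for $z$ if $i_{n+1}(z)>i_n(z)$. If $n$ is not a jump, let $f_n(z)$ be the $n$-th entry $u^n(z)_n$. If $n$ is a jump, let $f_n(z)$ be a symbol of $\Sigma$ which encodes, injectively, the record
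\begin{equation}\label{eq-record}
\Big( i_n(z) \, ,\ i_{n+1}(z) \, ,\ (t_m(z))_{\kappa_n(z)\leq m\leq n} \, ,\ (u^{n+1}(z)_m)_{0\leq m\leq n} \Big) \ .
\end{equation}
There are only countably many possible records. Each $f_n$ is locally constant.

If $z\in C$, then $i_n(z)$ is eventually equal to the least $i$ with $z\in T_{k_i}[A_i]$. So $f(z)\sim a^i(r_i(z))$, which proves (1). If $z\notin C$, then $i_n(z)\to\infty$, which proves (2).

The intervals $[\kappa_n,n]$ in \eqref{eq-record} leave no gaps. Indeed, $\kappa_n=0$ at the first jump, and for consecutive jumps $n<n'$ we have
\begin{equation}\label{eq-nogaps}
\kappa_{n'}=\kappa_{n+1}\leq n+1 \ .
\end{equation}

We check that $(z,z')\in R$ if and only if $f(z)\sim f(z')$. If both points lie in $C$, this follows from (1) and compatibility. The complement of $C$ is $R$-saturated by hypothesis. So if exactly one point lies in $C$, then both statements are false, by (1) and (2).

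Now let $z,z'\notin C$. If $(z,z')\in R$, then $(z,z')\in T_k$ for some $k$. For large $n$, neither point lies in any of the finitely many sets $N_{i,n}$ with $k_i<k$. For $k_i\geq k$, the sets $N_{i,n}$ and the maps $r_i$ do not distinguish $z$ from $z'$. Hence for large $n$ the two points have the same $i_n$ and $u^n$, and $\kappa_n\geq k$. It follows that $f(z)\sim f(z')$. Conversely, if $f(z)\sim f(z')$, then the two points eventually have the same jumps and records. There are infinitely many jumps, so \eqref{eq-nogaps} gives $t(z)\sim t(z')$.

It remains to show that $f$ is injective. If $f(z)=f(z')$, then the two points have the same jumps and records. If there are infinitely many jumps, then $t(z)=t(z')$ by \eqref{eq-nogaps}. Otherwise, let $n$ be the last jump, with $n=-1$ if there is none, and let $i=i_{n+1}(z)=i_{n+1}(z')$. The records give $t_m(z)=t_m(z')$ for $m\leq n$. The last record and the later entries give $a^i(r_i(z))=a^i(r_i(z'))$, so $r_i(z)=r_i(z')$. Both points lie in $T_{k_i}[A_i]$, and therefore $t_m(z)=t_m(z')$ for $m\geq k_i$. As $k_i\leq n+1$, we again have $t(z)=t(z')$. Thus $z=z'$.
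\endproof

For the rest of this section, $\Gamma$ acts on a Stone space $X$ with orbit relation $R$. A closed set $Y\subset X$ is \emph{codable} if $R|Y$ has a tail code. The empty set is codable.

\begin{prop}\label{prop-sum}
Let $Z\subset X$ be closed, and let $T\subset R|Z$ be an equivalence relation on $Z$ with a tail code. If $\{z\in Z\mid T[z]\neq R[z]\cap Z\}$ is covered by countably many codable sets, then $Z$ is codable. In particular, a closed set covered by countably many codable sets is codable.
\end{prop}

\proof
Let $Y_0,Y_1,\ldots$ be the codable sets, which we may assume lie in $Z$. We first choose compatible codes for them. Suppose that $c^0,\ldots,c^{j-1}$ are compatible. Apply Lemma~\ref{lem-key} to the space $Y_j$, with both relations equal to $R|Y_j$. Use the closed sets $Y_j\cap\gamma Y_i$ with the codes $c^i\circ\gamma^{-1}$, for $i<j$ and $\gamma\in\Gamma$, and a set $\Sigma$ of symbols not used by $c^0,\ldots,c^{j-1}$. In this case $C=Y_j\cap R[Y_0\cup\cdots\cup Y_{j-1}]$. By properties (1) and (2), the resulting code $c^j$ is compatible with the earlier ones.

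Now apply Lemma~\ref{lem-key} to $T\subset R|Z$ and the codes $c^j$. For the last assertion, take $T$ to be equality.
\endproof

\subsection{AF subgroupoids which cover the free orbits}

The first half of the next proof adapts the way hyperfiniteness is derived from finite asymptotic dimension in \cite{CJMST2023}. The second half extends the construction over the non-free points.

\begin{prop}\label{prop-cover}
Let $\Lambda$ act on a Stone space $Z$, and let $W\subset Z$ be a dense invariant set on which the action is free and satisfies $(*_d)$. Then there are open subgroupoids $\cL^0,\ldots,\cL^d$ of $\Lambda\ltimes Z$, whose relations are AF relations on $Z$, such that each $w\in W$ satisfies $\Lambda\times\{w\}\subset\cL^i$ for some $i$.
\end{prop}

\proof
Exhaust $\Lambda$ by finite sets $e\in B_0\subset B_1\subset\cdots$. We construct locally constant maps $s^i_n\colon W\to\Lambda$ with finite range, for $0\leq i\leq d$, such that the maps $\sigma^i_n(w)=s^i_n(w)\,w$ satisfy:
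\begin{enumerate}
\item[(a)] $\sigma^i_{n+1}$ is constant on the fibers of $\sigma^i_n$;
\item[(b)] for each $w\in W$ there is an $i$ such that $\sigma^i_{n+1}$ is constant on $B_nw$.
\end{enumerate}
Start with $s^i_0=e$. Given the maps $s^i_n$, choose a finite symmetric set $B\ni e$ containing all the sets $s^i_n(W)B_n$. Apply $(*_d)$ with $F=B^2$ to obtain $W_0,\ldots,W_d$. Let $L^i$ be the equivalence relation on $W$ generated by the pairs $(w,bw)$ with $w\in W_i$ and $b\in B$.

If $Bw$ meets $Bw'$, then $w'\in Fw$. So the classes of $L^i$ have cardinality at most some $N$. Thus $L^i[w]=J(w)w$, where $J(w)\subset B^N$ is a locally constant function of $w$. Embed $Z$ in the real line, and set $\pi^i(w)=\min L^i[w]$. By freeness, the element of $B^N$ taking $w$ to $\pi^i(w)$ is locally constant. Define $\sigma^i_{n+1}=\pi^i\circ\sigma^i_n$. Then (a) holds. If $w\in W_i$, then $\sigma^i_n(B_nw)\subset Bw\subset L^i[w]$, which gives (b).

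Fix $i$, and omit it from the notation. Let $O_n$ be the set of points of $Z$ having a neighborhood $O$ such that $s_n$ is constant on $O\cap W$. This is an open set containing $W$. As $W$ is dense, $s_n$ extends uniquely to a locally constant map on $O_n$. Set
\[
\cK_n=\{(\lambda,z)\mid z\in O_n \, ,\ \lambda z\in O_n \, ,\ s_n(\lambda z)\,\lambda=s_n(z)\} \ .
\]
This is an open, bounded, principal subgroupoid, and $\cK_0$ is the set of all units. For $w\in W$, freeness shows that $(\lambda,w)\in\cK_n$ if and only if $\sigma_n(\lambda w)=\sigma_n(w)$.

Let $k\leq n$ and $(\lambda,z)\in\cK_k$. By openness and (a), we have $s_n(\lambda w)\lambda=s_n(w)$ for all $w\in W$ near $z$. Therefore, if one of $z,\lambda z$ lies in $O_n$, then both do, and $(\lambda,z)\in\cK_n$. In particular, an arrow of $\cK_k$ which is composable with an arrow of $\cK_n$ belongs to $\cK_n$. So $\cK_0\cup\cdots\cup\cK_n$ is a subgroupoid, and Lemma~\ref{lem-AF} applies to $\cL^i=\bigcup_n\cK_n$.

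Finally, given $w\in W$, some index $i$ satisfies (b) for infinitely many $n$. For this index, $\Lambda\times\{w\}\subset\cL^i$.
\endproof

\begin{cor}\label{cor-stratum}
Let $Z\subset X$ be closed, and let $\Lambda$ and $W\subset Z$ be as in Proposition~\ref{prop-cover}. Assume that the $\Lambda$-orbits are contained in $\Gamma$-orbits, that $R[w]\cap Z=\Lambda w$ for all $w\in W$, and that $Z\setminus W$ is covered by countably many codable sets. Then $Z$ is codable.
\end{cor}

\proof
Suppose that $Z_{-1}=Z$ is not codable. Consider the closed sets
\[
\partial^i_\lambda=\{z\in Z\mid(\lambda,z)\notin\cL^i\} \ , \qquad 0\leq i\leq d \ , \quad \lambda\in\Lambda \ .
\]
Given a closed set $Z_{i-1}\subset Z$ which is not codable, let $T$ be the restriction to $Z_{i-1}$ of the relation of $\cL^i$. It has a tail code. If $z\in Z_{i-1}\cap W$ lies in none of the sets $\partial^i_\lambda$, then $T[z]=R[z]\cap Z_{i-1}$. So by Proposition~\ref{prop-sum}, there is a $\lambda$ for which $Z_i=Z_{i-1}\cap\partial^i_\lambda$ is not codable.

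After $d+1$ steps we reach a set $Z_d$ which is not codable, and which misses $W$ by Proposition~\ref{prop-cover}. Then $Z_d$ is covered by countably many codable sets, contradicting Proposition~\ref{prop-sum}.
\endproof

\subsection{Proof of Theorem~\ref{thm-codes}}

Part (1) is Corollary~\ref{cor-stratum} with $\Lambda=\Gamma$ and $W=Z=X$.

For part (2), we pass to free actions of normalizer quotients, as Schneider and Seward \cite{SS2024} do in the Borel setting. A virtually polycyclic group satisfies the ascending chain condition on subgroups, and its subquotients are virtually polycyclic. Write $X^H$ for the fixed set of a subgroup $H$, and $W_H$ for the set of points whose stabilizer is exactly $H$.

Suppose that $X$ is not codable. Choose $H$ maximal among the subgroups for which $X^H$ is not codable. Then $X^H\setminus W_H$ is the union of the codable sets $X^{\langle H,\gamma\rangle}$, for $\gamma\notin H$. By Proposition~\ref{prop-sum}, the closure $Z$ of $W_H$ is not codable.

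The group $\Lambda=N_\Gamma(H)/H$ acts on $Z$. Its action on $W_H$ is free, and satisfies some $(*_d)$ by Lemma~\ref{lem-noncompact}. Let $w\in W_H$, and suppose that $\gamma w\in Z$. Then $H\subset\gamma H\gamma^{-1}$. Equality holds, since otherwise the groups $\gamma^nH\gamma^{-n}$ would form a strictly ascending chain. Thus $R[w]\cap Z=\Lambda w$. Corollary~\ref{cor-stratum} now shows that $Z$ is codable, a contradiction. \qed

\section{Completeness of types}\label{sec-proofs}

We use the notation of Section~\ref{subsec-basics}, and write $\xi=\xi(\fX,\Gamma,\Phi)$.

\subsection{Proof of Theorem~\ref{thm-invariance}}

Let $U\subset\fX$ be a non-empty clopen set, which is the union of $a$ atoms of $\cP_k$. Call a measure on $U$ invariant if it is preserved by every Borel bijection between Borel subsets of $U$ whose graph lies in $R_\Phi$. Such a bijection is given by elements of $\Gamma$ on countably many Borel pieces, so $\mu/\mu(U)$ is invariant. Conversely, for $\ell\geq k$, an invariant measure gives equal mass to the $an_\ell/n_k$ atoms of $\cP_\ell$ in $U$. So $\mu/\mu(U)$ is the only invariant probability measure on $U$.

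Let $\xi(U)$ be the least common multiple of the reduced denominators of its values on clopen sets. Then $\xi(U)$ depends only on $R_\Phi|U$ up to $\cong$, and
\[
\xi(U)={\rm lcm}\{an_\ell/n_k\mid\ell\geq k\} \ , \qquad \text{so that} \quad n_k\cdot\xi(U)=a\cdot\xi \ .
\]
Hence $\xi(U)$ has the type of $\xi$, and $\xi(\fX)=\xi$. Both assertions follow. \qed

\subsection{Proof of Theorem~\ref{thm-criterion}}

Consider the tail relation on a product $\prod_nD_n$ of finite sets with $\#D_n\geq2$ and $\prod_n\#D_n=\xi$. It is unchanged if each $D_n$ is factored into sets of prime cardinality, or if the coordinates are permuted. So up to $\cong$ it depends only on $\xi$, and we denote it by $E_\xi$. It is a minimal AF relation, and its only invariant probability measure is the product of the uniform measures.

\begin{prop}\label{prop-model}
If the odometer $(\fX,\Gamma,\Phi)$ has no essential holonomy, and $R_\Phi$ has a tail code, then $R_\Phi\cong E_\xi$.
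\end{prop}

\proof
We first find a copy of $E_\xi$ in $R_\Phi$ which exhausts almost every orbit, by an approximation in the manner of Dye \cite{Dye1959}.

We will choose integers $0=\ell_0<\ell_1<\cdots$. Set $V_n=U_{\ell_n}$, and let $D_n$ be the set of atoms of $\cP_{\ell_{n+1}}$ contained in $V_n$. We will also choose maps $\pi_n\colon V_n\to V_{n+1}$ such that, on each $P\in D_n$, the map $\pi_n$ agrees with an element of $\Gamma$ carrying $P$ onto $V_{n+1}$. Set $\sigma_n=\pi_{n-1}\circ\cdots\circ\pi_0\colon\fX\to V_n$, with $\sigma_0$ the identity.

For any such choices, define the \emph{itinerary} of $v\in V_m$ to be the sequence of atoms in $D_m,D_{m+1},\ldots$ which contain $v,\pi_m(v),\ldots$ respectively. By induction on $n$, the words in $D_m\times\cdots\times D_{n-1}$ correspond bijectively, through itineraries, to the atoms of $\cP_{\ell_n}$ in $V_m$, and $\pi_{n-1}\circ\cdots\circ\pi_m$ carries each of these atoms onto $V_n$ by a single element of $\Gamma$. So the itinerary is a homeomorphism $V_m\to\prod_{n\geq m}D_n$.

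In particular, $\fX$ is identified with $\prod_{n\geq0}D_n$, where $\prod_n\#D_n=\xi$, and $\mu$ is identified with the product measure. Two points agree in all positions $n\geq m$ exactly when they have the same image under $\sigma_m$. Therefore
\[
S=\{(x,y)\mid\sigma_n(x)=\sigma_n(y)\text{ for some }n\}\subset R_\Phi
\]
is a copy of $E_\xi$, and its only invariant probability measure is $\mu$. Note also that $\sigma_n$ pushes $\mu$ forward to $\mu/\mu(V_n)$ on $V_n$.

We now make the choices. Enumerate $\Gamma=\{\gamma_0,\gamma_1,\ldots\}$. Let $R_k$ be the relation of having the same tail code in all positions $m\geq k$. These relations are closed, have finite classes, and increase to $R_\Phi$. Suppose that $\sigma_n$ is defined, and set $\varepsilon=2^{-n}$. Choose $k$ so large that
\[
\mu\{x\mid(\sigma_n(x),\sigma_n(\gamma_jx))\notin R_k\}<\varepsilon \qquad \text{for all } j\leq n \ .
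\]
Embed $\fX$ in the real line, and choose a Borel map $g\colon V_n\to\Gamma$ with $g(v)v=\min R_k[v]$. Borel sets can be approximated in measure by clopen sets. So there are an $\ell>\ell_n$ and a map $g'\colon V_n\to\Gamma$, constant on the atoms of $\cP_\ell$, with $\mu\{g\neq g'\}<\varepsilon\mu(V_n)$. Let $u\colon\fX\to U_\ell$ carry each atom of $\cP_\ell$ onto $U_\ell$ by an element of $\Gamma$. Set $\ell_{n+1}=\ell$, and
\[
\pi_n(v)=u(g'(v)v) \ .
\]
This map has the required form. It identifies any two $R_k$-related points of $V_n$ at which $g=g'$. Hence
\[
\mu\{x\mid\sigma_{n+1}(x)\neq\sigma_{n+1}(\gamma_jx)\}<3\cdot2^{-n} \qquad \text{for all } j\leq n \ .
\]
It follows that $B_\gamma=\{x\mid(x,\gamma x)\notin S\}$ is $\mu$-null for every $\gamma\in\Gamma$.

We claim that the closure of $B_\gamma$ is null as well. Let $x\notin B_\gamma$ be a point without holonomy, and choose $n$ with $\sigma_n(x)=\sigma_n(\gamma x)$. The map $\sigma_n$ agrees with some $\alpha\in\Gamma$ near $x$, and with some $\beta\in\Gamma$ near $\gamma x$. Then $\alpha^{-1}\beta\gamma$ fixes $x$, and so it is the identity near $x$. Thus $\sigma_n(y)=\sigma_n(\gamma y)$ for all $y$ near $x$, and $x\notin\overline{B_\gamma}$. The points with holonomy form a null set, so the claim follows.

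The sets $\overline{B_\gamma}$ are therefore $S$-thin, and they cover $\{x\mid R_\Phi[x]\neq S[x]\}$. Theorem~\ref{thm-absorption} gives $R_\Phi\cong S$.
\endproof

A $\ZZ$-odometer is free, and its orbit relation has a tail code by Theorem~\ref{thm-codes}. So Proposition~\ref{prop-model} applies to it too, and (1) implies (2) in Theorem~\ref{thm-criterion}. Clearly (2) implies (3). If (3) holds, then some non-empty clopen set in $\fX$ is codable. Its translates are codable and cover $\fX$, so (1) follows from Proposition~\ref{prop-sum}.

Now take two odometers without essential holonomy which satisfy these conditions. Their orbit relations are copies of $E_\xi$ and $E_{\xi'}$. If $\xi=\xi'$, they are orbit equivalent. If $\xi$ and $\xi'$ have the same type, then their exponents differ at only finitely many primes, and are finite at those primes. So $\xi=a\eta$ and $\xi'=a'\eta$ for a Steinitz number $\eta$ and positive integers $a,a'$. Fixing finitely many coordinates then gives clopen sets on which $E_\xi$ and $E_{\xi'}$ both restrict to copies of $E_\eta$. Thus the odometers are stably orbit equivalent. The converse implications are Theorem~\ref{thm-invariance}. \qed

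\subsection{Proofs of Theorem~\ref{thm-main} and Corollary~\ref{cor-solenoids}}

The following observation is essentially known; compare \cite{HLhol,Joseph2024}.

\begin{lemma}\label{lem-holonomy}
An odometer of a virtually polycyclic group has no essential holonomy.
\end{lemma}

\proof
Every subgroup of $\Gamma$ is finitely generated, so there are only countably many. Hence it suffices to show that if the set $W_H$ of points with stabilizer $H$ has positive measure, then none of its points has holonomy.

The sets $\gamma W_H=W_{\gamma H\gamma^{-1}}$ all have the same measure, and any two are equal or disjoint. So $N_\Gamma(H)$ has finite index, and contains a normal subgroup $N$ of finite index in $\Gamma$. Choose a minimal closed $N$-invariant subset of $\fX$. Its $\Gamma$-translates are $N$-minimal, are finite in number, and cover $\fX$. So they form a clopen partition, and every closed $N$-invariant set is a union of them. In particular, $\fX^H$ is open. Thus $H$ is the identity near each point of $W_H$.
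\endproof

Theorem~\ref{thm-main} now follows from Theorem~\ref{thm-codes}(2), Lemma~\ref{lem-holonomy} and Theorem~\ref{thm-criterion}.

For Corollary~\ref{cor-solenoids}, recall from \cite[Section~7]{HLtype} that the monodromy action of $\pi_1(M_0)$ on the fiber of $\cM$ is an odometer of type $\tau[\cM]$. By path lifting, its orbits are the intersections of the leaves with the fiber. So the corollary is Theorem~\ref{thm-main}(2) for the two monodromy actions. \qed

\subsection{Proof of Theorem~\ref{thm-free}}

The orbit relation of a $\ZZ$-action has a tail code by Theorem~\ref{thm-codes}, so the condition is necessary. For the converse, let $(\fX,\Gamma,\Phi)$ be free, minimal and almost finite, and assume that $R_\Phi$ has a tail code. We build a large AF subrelation from nested tilings, an idea which goes back to Forrest \cite{Forrest2000} for $\ZZ^d$.

Exhaust $\Gamma$ by finite sets $e\in B_1\subset B_2\subset\cdots$. We construct maps $\sigma_n(x)=s_n(x)x$, with $s_n\colon\fX\to\Gamma$ locally constant and $s_0=e$, whose fibers increase with $n$, and such that for $n\geq1$ every non-empty fiber $C'$ of $\sigma_n$ satisfies
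\begin{equation}\label{eq-folner}
\#\{x\in C'\mid B_nx\subset C'\}>(1-1/n)\cdot\#C' \ .
\end{equation}
Given $\sigma_{n-1}$, choose a finite symmetric set $A\ni e$ containing the range of $s_{n-1}$. Take a partition into sets $gC_j$ as in Section~\ref{subsec-dad}, with $F=AB_n$. Define $\pi(gc)=c$ for $g\in J_j$ and $c\in C_j$, and set $\sigma_n=\pi\circ\sigma_{n-1}$. For a fiber $C$ of $\pi$, set $C'=\sigma_{n-1}^{-1}(C)$ and $C^\circ=\{x\in C\mid AB_nx\subset C\}$. Then
\[
B_nC^\circ\subset C'\subset AC \ , \qquad \#C^\circ\geq(1-\delta\,\#F)\,\#C \ , \qquad \#(AC)\leq(1+\delta)\,\#C \ .
\]
So \eqref{eq-folner} holds when $\delta$ is small enough.

Let $S$ be the relation of lying in a common fiber of some $\sigma_n$. By freeness and Lemma~\ref{lem-AF}, it is AF, and the sets $\partial_\gamma=\{x\mid(x,\gamma x)\notin S\}$ are closed. Given a non-empty open set $O$, there is an $n$ such that every set $B_nx$ meets $O$. By \eqref{eq-folner}, each $S$-class contains such a set, and so $S$ is minimal. If $\gamma\in B_n$, then $\partial_\gamma$ occupies a proportion less than $1/n$ of each fiber of $\sigma_n$. Hence $\nu(\partial_\gamma)\leq1/n$ for every $S$-invariant probability measure $\nu$, and $\partial_\gamma$ is thin.

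Theorem~\ref{thm-absorption} now gives $R_\Phi\cong S$. Every minimal AF relation on a Cantor space is orbit equivalent to a minimal $\ZZ$-action \cite{GPS1995,GPS2004}, and the first assertion follows.

For the groups listed in the theorem, free Cantor actions are almost finite by Theorem~\ref{thm-CJMST}. In the locally nilpotent case, \cite[Theorem~1.2]{SS2024} states that the orbit relation of a free action on a zero-dimensional Polish space embeds continuously in $E_0$. In the other cases, Theorems~\ref{thm-CJMST} and~\ref{thm-codes}(1) provide the tail code. \qed

\section{Examples}\label{sec-examples}

\subsection{Polycyclic odometers}

\begin{ex}
{\rm
Let $p\neq q$ be primes, and write $\ZZ_p$ for the $p$-adic integers. Both $\ZZ$ and $\ZZ^2$ act minimally on $\ZZ_p\times\ZZ_q$ by translations, the first diagonally and the second coordinatewise. The integer Heisenberg group has an odometer defined by the subgroups $\{(p^\ell a,q^\ell b,(pq)^\ell c)\mid a,b,c\in\ZZ\}$; see \cite[Section~5]{HLtype}. All three actions have Steinitz order $(pq)^\infty$, so they are orbit equivalent by Theorem~\ref{thm-main}.

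The typeset of the $\ZZ^2$-action, in the sense of \cite{HLtype}, contains the type of $p^\infty$, and that of the $\ZZ$-action does not. So Theorem~\ref{thm-invariance} has no analogue for typesets.
}
\end{ex}

\begin{ex}
{\rm
Let $A\in{\rm SL}(2,\ZZ)$ be hyperbolic. The polycyclic group $\ZZ^2\rtimes_A\ZZ$ has exponential growth, and acts on $\ZZ_p^2$ by the maps $x\mapsto A^nx+v$. This is an odometer of Steinitz order $p^\infty$. The points of the dense set $\ZZ^2$ have infinite stabilizers, and have holonomy. By Theorem~\ref{thm-main}, there is nevertheless a single homeomorphism of $\ZZ_p^2$ with exactly the same orbits, and it can be chosen conjugate to $x\mapsto x+1$ on $\ZZ_p$.
}
\end{ex}

\subsection{Other groups}

\begin{ex}
{\rm
Let $\Gamma$ act on the rooted $d$-ary tree, transitively on each level. The boundary action is an odometer of Steinitz order $d^\infty$. Call a boundary point $x$ \emph{regular} for $\gamma$ if $\gamma$ acts near $x$ by replacing one finite prefix with another. Assume that each $\gamma\in\Gamma$ has only countably many points which are not regular. It suffices to check this on generators, and it holds for the Grigorchuk, Gupta--Sidki and Basilica groups \cite{Nekrashevych2005}.

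The pairs $(x,\gamma x)$ with $x$ regular for $\gamma$ form an open subrelation $T$ of the tail relation, so $T$ is AF. Every $x$ outside a countable set satisfies $T[x]=R_\Phi[x]$ and has no holonomy. Single points are codable, so $R_\Phi$ has a tail code by Proposition~\ref{prop-sum}. By Theorem~\ref{thm-criterion}, the action is orbit equivalent to the $d$-adic $\ZZ$-odometer.
}
\end{ex}

\begin{ex}
{\rm
Some hypothesis is needed in Theorem~\ref{thm-main}. A relation with a tail code is Borel hyperfinite, and a free action which preserves a probability measure can be hyperfinite only if the group is amenable \cite{JKL2002}. So by Theorem~\ref{thm-criterion}, a free odometer of a non-amenable group is never stably orbit equivalent to a $\ZZ$-odometer, although some $\ZZ$-odometer has the same type.
}
\end{ex}

\end{document}
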